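\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\allowdisplaybreaks

\begin{document}
\title{On one dimensional Schr\"odinger maps in the critical space $BV$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Schr\"odinger maps from the line into an arbitrary compact oriented Riemannian surface, with initial data of bounded variation. This class is invariant under scaling, and its elements may have jumps and infinite energy. We prove global well-posedness when the total variation is small. We prove local well-posedness for any total variation if the jumps are small enough, and so for all continuous data. The derivative of the solution obeys the $L^1$--$L^\infty$ estimate of the free equation. The proof uses an interaction functional of Glimm type and no integrability. For the round sphere the result concerns the binormal flow of curves of finite total curvature, with curved sides and corners in arbitrary position.
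\end{abstract}

\section{Introduction}

In the approximation of Da Rios \cite{DaR}, a vortex filament parametrized by arclength moves by the binormal flow $\chi_t=\chi_x\wedge\chi_{xx}$. Its tangent $u=\chi_x$ is then a Schr\"odinger map into the round sphere. More generally, let $\Sigma$ be a compact oriented Riemannian surface without boundary, with complex structure $J$ and Gauss curvature $K$. The initial value problem for Schr\"odinger maps is
\begin{equation}\label{SM}
u_t=J\nabla_xu_x,\qquad u(0,\cdot)=u_0:\R\to\Sigma .
\end{equation}
Following \cite{Has,CSU}, let $q\in\mathbb C$ be the coordinate of $u_x$ in a frame that is parallel in $x$. It solves
\begin{equation}\label{NLS}
iq_t+q_{xx}+Vq=0,\qquad V_x=r\,\partial_x|q|^2,\qquad r=\tfrac12K(u).
\end{equation}
For constant $K$ this is the cubic NLS, which is completely integrable. For variable $K$ it is nonlocal and no Lax pair is known.

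The scaling $u(\lambda^2t,\lambda x)$ preserves the total variation of $u_0$, which for smooth data is $\|q(0)\|_{L^1}$. A jump of $u_0$ corresponds to a Dirac mass in $q(0)$ and to a corner of the filament. Banica and Vega \cite{BV20} and Bravin and Vega \cite{BrV} solve the cubic NLS with Dirac masses placed on a lattice. The lattice makes the problem periodic after a pseudo-conformal transformation, and it keeps the non-resonant phases away from zero.

A general measure has no such gap. Two masses at distance $d$ act separately for $t\ll d^2$ and as one for $t\gg d^2$, and these mergers may occur at infinitely many scales. Since $|q|^2$ has size $1/t$, a perturbative argument loses a fixed factor on each dyadic interval of time, however small the datum is. We show that the true losses are summable, and that this does not depend on integrability. For every target $\Sigma$ we obtain:
\begin{itemize}
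\item (i) Global well-posedness for all data of small total variation, with
$\|u_x(t)\|_{L^\infty}\le C\,t^{-1/2}\Var u_0$.
\item (ii) Local well-posedness, with the same estimate, for data of arbitrarily large variation whose jumps are small in terms of that variation. This covers every continuous map of bounded variation.
\end{itemize}

The proof writes $q$ as a sum of waves issued from point sources. Along each ray the nonlinearity mainly rotates the phase of a wave, and this does not change its size. What remains is controlled by the pairs of sources whose distance is comparable to $\sqrt t$, and we turn it into new sources. Each pair contributes essentially at one scale only. Hence the total size of the new sources is quadratic in the datum, as for the waves in Glimm's theorem on conservation laws \cite{Gl}.

Some restriction on the jumps is needed: on a flat torus, a jump between two points joined by two minimizing geodesics has two self-similar evolutions. We do not treat large data globally in time, nor targets of higher dimension. We also do not treat data of infinite variation, such as the non-summable sequences of \cite{BrV}.

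\subsection{Connection with previous results}

For general targets, global well-posedness of \eqref{SM} in $H^2$ is due to Chang, Shatah and Uhlenbeck \cite{CSU} for surfaces, and to Rodnianski, Rubinstein and Staffilani \cite{RRS} for K\"ahler manifolds. Li \cite{Li} studies the long time behaviour of small localized solutions with values in a surface. We know of no earlier well-posedness result for \eqref{SM} at critical regularity when $K$ is not constant.

For the round sphere, the self-similar solutions are described in \cite{GRV}, and curves with one corner are treated in \cite{BV15}. The critical solutions with several singularities in \cite{BV20,BrV,Gu,BLTV1,BLTV2} have their Dirac masses on a lattice. Jerrard and Smets \cite{JS} construct generalized binormal flows of rough closed curves and prove weak-strong uniqueness. The cubic NLS is well-posed in $H^s$ for $s>-1/2$ by \cite{HKV}, where integrability is essential. Bounds in negative Sobolev spaces that do not use integrability are found in \cite{KT,IMT}; these spaces are subcritical.

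Besides Glimm's functional, we borrow the phase correction along rays from \cite{HN}, the testing by wave packets from \cite{IT}, and normal forms from \cite{Sh}. Our subtraction of the resonant potential is a local version of the one in \cite{BV20,BrV}. The intrinsic distance between two solutions is used for uniqueness in \cite{SW}.

\section{Well-posedness results for initial data in $BV$}

We embed $\Sigma$ isometrically in $\R^N$. Variations and $L^2$ distances are computed in $\R^N$, and maps of bounded variation are taken right-continuous. A \emph{weak solution} on $(0,T)$ is a continuous map $u:(0,T)\times\R\to\Sigma$ with $u_x\in L^\infty_{loc}$ which satisfies
\begin{equation}\label{chart}
iz_t+z_{xx}+\Gamma(z)z_x^2=0
\end{equation}
in distributions, in every conformal chart $z$ with Christoffel symbol $\Gamma$.

A datum is \emph{regular} if it is smooth and all its derivatives of positive order are integrable. We use the following result of \cite{CSU} and \cite[Theorem 1.3]{RRS}. If $\partial_xu_0\in H^k$ for all $k$, then \eqref{SM} has a unique global smooth solution with $u_x\in C(\R;H^k)$ for all $k$. On bounded time intervals these norms are bounded in terms of those of the datum. When $u_0$ is regular we call $u$ a \emph{regular solution}.

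\begin{Theorem}\label{main}
Let $L\ge1$ and $0<\gamma<1/4$. There are $c,C>0$, depending only on $\Sigma,L,\gamma$, with the following property. For $T\in(0,\infty]$ let $\mathcal D_T$ be the set of maps $u_0:\R\to\Sigma$ with $\Var u_0\le L$ whose variation on every interval of length $\sqrt T$ is at most $c$.

For each $u_0\in\mathcal D_T$, the regular solutions issued from the mollifications of $u_0$ converge to a weak solution $u$ on $(0,T)$, and
\begin{equation}\label{bounds}
t^{1/2}\|u_x(t)\|_{L^\infty}+t^{-1/4}\|u(t)-u_0\|_{L^2}\le C\Var u_0,\qquad 0<t<T .
\end{equation}
If $u_0$ is regular, then $u$ is the regular solution. If $u_0,v_0\in\mathcal D_T$ and $d_0=\|u_0-v_0\|_{L^2}$, then
\begin{equation}\label{holder}
\|u(t)-v(t)\|_{L^2}\le C\big(d_0+t^\gamma d_0^{\,1-4\gamma}\big),\qquad 0<t<T .
\end{equation}
In particular:
\begin{itemize}
\item (Global well-posedness) If $\Var u_0\le c$, one can take $T=\infty$. In this case $u$ is the only weak solution that satisfies \eqref{bounds}.
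\item (Local well-posedness) If $\Var u_0\le L$ and all jumps of $u_0$ are smaller than $c$, then $u_0\in\mathcal D_T$ for some $T>0$. For any regular data in $\mathcal D_T$ that converge to $u_0$ in $L^2$, the solutions converge to $u$.
\end{itemize}
\end{Theorem}

For the round sphere $u_t=\partial_x(u\wedge u_x)$, so the relations $\chi_x=u$, $\chi_t=u\wedge u_x$ define a binormal flow. Its curvature is at most $Ct^{-1/2}$ times the total curvature of the initial curve, and it tends to that curve uniformly as $t\to0$.

Theorem \ref{main} is proved in Section \ref{sec:proof}.

\subsection{Example: one jump and self-similar solutions}

The solutions with a single jump describe all small solutions near the initial line and at large times.

\begin{Proposition}\label{self}
Let $|u_+-u_-|\le c$. The solution with datum $u_-$ for $x<0$ and $u_+$ for $x\ge0$ is $g(x/\sqrt t)$, where $g$ is smooth and $\nabla_xg'=\frac x2Jg'$. Moreover, let $\Var u_0\le c$. Then $u(\lambda^2t,x_0+\lambda x)$ converges to such a solution, locally uniformly in $t>0$, with $u_\pm=u_0(x_0\pm)$ as $\lambda\to0$ and with $u_\pm=u_0(\pm\infty)$ as $\lambda\to\infty$.
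\end{Proposition}

Since $|g'|$ is constant, the rate $t^{-1/2}$ in \eqref{bounds} is sharp. The proof is in Section \ref{sec:self}.

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Let $u$ be a regular solution. Take a unit vector field $e$ along $u$ with $\nabla_xe=0$, and with $\nabla_te=0$ on $x=0$. We write $(a+ib)e=ae+bJe$ and define $q$ and the real function $V$ by $u_x=qe$ and $\nabla_te=-iVe$. Then $u_t=iq_xe$. The identities $\nabla_tu_x=\nabla_xu_t$ and $\nabla_x\nabla_te=R(u_x,u_t)e$ give \eqref{NLS}.

On bounded time intervals $V$ is bounded with all its derivatives. So the free group and multiplication by $V$ are bounded on the modulation space $M^{1,1}$, which lies between $W^{2,1}$ and $L^1$. It follows that
\begin{equation}\label{qual}
e^{-it\partial_x^2}q(t)\in C^1(\R;L^1).
\end{equation}

A \emph{perturbation} of $u$ is a function $\psi\in C([0,\infty);L^2)$ with
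\begin{equation}\label{lin}
|i\psi_t+\psi_{xx}+V\psi|\le\|K\|_{L^\infty}|q|^2|\psi| .
\end{equation}
If $\psi e$ solves the linearized equation $\nabla_t(\psi e)=J\big(\nabla_x^2(\psi e)+R(\psi e,u_x)u_x\big)$, then \eqref{lin} holds. We fix $\delta=1/25$, write $\jb x=(1+x^2)^{1/2}$, and measure the concentration of the datum by the increasing function
\[
\varsigma(s)=\sup_y\int\jb{(x-y)/\sqrt s}^{-\delta}|q(0,x)|\,dx .
\]
The theorem follows from two lemmas. The first one is the main estimate.

\begin{Lemma}\label{apriori}
For every $L$ there are $c_0,C>0$ as follows. Let $u$ be a regular solution with $\ell=\|q(0)\|_{L^1}\le L$ and $\varsigma(s)\le c_0$. Then for $s\le t\le64s$ and every perturbation $\psi$,
\[
s^{1/2}\|q(t)\|_{L^\infty}+s^{-1/4}\|u(t)-u(s)\|_{L^2}\le C\ell,\qquad
\|\psi(t)\|_{L^2}\le e^{C\varsigma(s)}\|\psi(s)\|_{L^2}.
\]
\end{Lemma}

\begin{Lemma}\label{dist}
Let $u,v$ be weak solutions such that $u_x,v_x$ are bounded and $u-v\in L^\infty L^2$ on $[s,t]\times\R$. Then, with $C=C(\Sigma)$,
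\[
\|u(t)-v(t)\|_{L^2}\le C\exp\Big(C\int_s^t\|u_x\|_{L^\infty}^2+\|v_x\|_{L^\infty}^2\Big)\|u(s)-v(s)\|_{L^2}.
\]
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{main}]
The constants will not depend on $T$, so we may assume $T<\infty$. Let $\varrho_h$ be a mollifier supported in $[-h,h]$ and $\pi_\Sigma$ the nearest point projection. Consider the data
\begin{equation}\label{family}
\pi_\Sigma\big(\varrho_h*((1-s)u_0+sv_0)\big),\qquad 0<h\le\sqrt T,\quad 0\le s\le1,
\end{equation}
where $s\in\{0,1\}$ or $h\ge C_1d_0^2$. If $c$ is small and $C_1$ is large, the argument of $\pi_\Sigma$ lies in a tubular neighbourhood where $|d\pi_\Sigma|\le2$. These data are regular and have length at most $2L$. Splitting the integral that defines $\varsigma$ at $|x-y|=R\sqrt t$, we get
\[
\varsigma(t)\le CR\min(c,\sqrt t/h)+2LR^{-\delta},\qquad t\le T,\quad R\ge1 .
\]
So $\varsigma(T)$ is as small as we wish if $c$ is small, and $\varsigma(t)\le C(\sqrt t/h)^{\delta/2}$ for $t\le h^2$. We apply Lemma \ref{apriori} at the times $64^{-m}t$, $m\ge1$. It shows that the solutions with data \eqref{family} satisfy \eqref{bounds}, and that their perturbations satisfy
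\begin{equation}\label{growth}
\|\psi(t)\|_{L^2}\le C(1+t/h^2)^\gamma\|\psi(0)\|_{L^2}.
\end{equation}
By Lemma \ref{dist} these solutions are locally Lipschitz in $h$ and $s$ for the $L^2$ distance. By interpolation they depend continuously on the parameters in every $C^k$. Their difference quotients therefore converge weakly to solutions of the linearized equation, and \eqref{growth} bounds the derivatives in $h$ and $s$.

Let $u^h$ and $v^h$ be the solutions with $s=0$ and $s=1$. Since $\|\partial_hu^h(0)\|_{L^2}\le Ch^{-1/2}$ and $\gamma<1/4$, the family $u^h$ has a limit $u$ as $h\to0$, and
\[
\|u^h(t)-u(t)\|_{L^2}\le Ch^{1/2}(1+t/h^2)^\gamma .
\]
The limit satisfies \eqref{bounds}. If $u_0$ is regular, Lemma \ref{dist} shows that $u$ is the regular solution. To prove \eqref{holder} put $h=C_1d_0^2$. If $h\ge\sqrt t$ it follows from \eqref{bounds}. Otherwise we use the last inequality for $u$ and $v$, together with $\|u^h(t)-v^h(t)\|_{L^2}\le Cd_0(t/h^2)^\gamma$, which comes from integrating \eqref{growth} in $s$.

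By the Lipschitz bound, $u^h\to u$ locally uniformly in $t>0$. In a chart, $(i\partial_t+\partial_x^2)z^h$ is locally bounded, so it converges weakly-$*$. The identity
\begin{equation}\label{null}
z_x^2=\tfrac12(i\partial_t+\partial_x^2)(z^2)-z\,(i\partial_t+\partial_x^2)z
\end{equation}
holds for $z^h$ and, by mollification, for the limit. Hence $(z^h_x)^2\rightharpoonup z_x^2$ and $u$ is a weak solution.

Finally let $\Var u_0\le c$ and let two weak solutions $u,v$ with datum $u_0$ satisfy \eqref{bounds}. Lemma \ref{dist} gives $\|u(t)-v(t)\|_{L^2}\le C(t/s)^{Cc^2}s^{1/4}$. For small $c$ this tends to zero with $s$.
\end{proof}

\subsection{Proof of Lemma \ref{dist}}

Mollifying \eqref{chart} in $(t,x)$ shows that for smooth real $f$
\begin{equation}\label{chain}
\partial_tf(u)=\partial_x\big(df(Ju_x)\big)-\nabla^2f(u_x,Ju_x).
\end{equation}
The same holds for the pair $(u,v)$ and functions on $\Sigma\times\Sigma$. Let $\Phi$ be smooth, positive off the diagonal, and equal to the squared geodesic distance near it.

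Near the diagonal, identify the two tangent planes by parallel transport along the geodesic, parametrized by $[0,1]$. The Jacobi field with end values $\zeta=(\zeta_1,\zeta_2)$ has derivative $\zeta_2-\zeta_1+O(\Phi|\zeta|)$. The second variation formula gives $\nabla^2\Phi(\zeta,\zeta)=2|\zeta_2-\zeta_1|^2+O(\Phi|\zeta|^2)$. Parallel transport commutes with $J$, so polarization gives $|\nabla^2\Phi(\zeta,J\zeta)|\le C\Phi|\zeta|^2$. By compactness this holds everywhere, as does $|d\Phi|\le C\Phi^{1/2}$.

Integrate \eqref{chain} for $\Phi(u,v)$ against a cut-off at scale $R$. The flux term is $O(R^{-1/2})$. Let $R\to\infty$ and use Gronwall's inequality and $\Phi(u,v)\sim|u-v|^2$. \qed

\subsection{Proof of Lemma \ref{apriori}}

\subsubsection{Reduction to one step}

Let $G_y(t,x)=t^{-1/2}e^{i(x-y)^2/4t}$. A \emph{configuration} of a regular solution is a countable family $(y_j,a_j,\eps_j)$ with $\eps_j>0$ and
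\[
q(1)=\sum_jG_{y_j}(1)\,a_j,\qquad \operatorname{supp}\hat a_j\subset[-1,1],\qquad \|a_j\|_{L^\infty}\le\eps_j .
\]
Put $\omega_j=\|a_j'\|_{L^\infty}\le\eps_j$ and $\vartheta(d)=\min(d,d^{-\delta})$, and define
\[
E=\sum_j\eps_j,\quad \Omega=\sum_j\omega_j,\quad
\Theta=\sum_{j,l}\eps_j\eps_l\,\vartheta(|y_j-y_l|),\quad
\sigma=\sup_y\sum_j\eps_j\jb{y-y_j}^{-\delta}.
\]
The interaction $\Theta$ gives little weight both to distant pairs and to pairs that have already merged.

\begin{Lemma}\label{step}
For every $L$ there are $\sigma_*,C>0$ as follows. If a regular solution has a configuration with $E\le L$ and $\sigma\le\sigma_*$, then for $1\le t\le64$ and every perturbation $\psi$,
\[
\|q(t)\|_{L^\infty}+\|u(t)-u(1)\|_{L^2}\le CE,\qquad \|\psi(t)\|_{L^2}\le e^{C\sigma}\|\psi(1)\|_{L^2}.
\]
Moreover $u(64t,8x)$ has a configuration made of the points $y_j/8$, with weights at least $\eps_j$, and of new points, such that
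\begin{equation}\label{rec}
E'\le E+3\Omega+C\Theta,\qquad \Omega'\le\tfrac34\Omega+C\Theta .
\end{equation}
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{apriori} from Lemma \ref{step}]
Write $\varsigma=\varsigma(s)\le\ell$; we may assume $\varsigma>0$. By \eqref{qual} we can choose $t_0=64^{-M}s$ so small that $f=e^{-it_0\partial_x^2}q(t_0)$ satisfies $\|f-q(0)\|_{L^1}\le\varsigma$. Rescale so that $t_0=1$. Cut the line into intervals $I_j$ of length $\lambda\le1$ and centres $y_j$, and put
\[
\eps_j=\int_{I_j}|f|,\qquad a_j(x)=(4\pi i)^{-1/2}\int_{I_j}e^{i(y_j-y)(2x-y-y_j)/4}f(y)\,dy .
\]
This is a configuration with $E_0\le2\ell$ and $\omega_j\le\lambda\eps_j$. We choose $\lambda$ so that $\Omega_0\le\varsigma$.

We apply Lemma \ref{step} repeatedly, with $2L+1$ in place of $L$. To the $m$-th configuration we attach the measure $\mu_m=\sum_j\eps_j\delta_{8^my_j}$. These measures increase with $m$. Let $\nu_m=E_m-E_0$ be the added mass. For $m\le M$,
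\[
\sigma_m\le\sup_y\int\jb{(x-y)/\sqrt s}^{-\delta}d\mu_m(x)\le4\varsigma+\nu_m .
\]
Since $\sum_{l\ge0}\vartheta(8^ld)\le C\jb d^{-\delta}$ and $\mu_l\le\mu_m$ for $l\le m$,
\[
\sum_{l\le m}\Theta_l\le C\iint\jb{(x-y)/\sqrt s}^{-\delta}d\mu_m(x)\,d\mu_m(y)\le C(\ell\varsigma+\varsigma\nu_m+\nu_m^2).
\]
Summing \eqref{rec}, we find $\nu_{m+1}\le C\big(\Omega_0+\sum_{l\le m}\Theta_l\big)\le C_2(\varsigma+\nu_m^2)$, provided that $\nu_m\le1$ and $4\varsigma+\nu_m\le\sigma_*$. If $c_0$ is small, induction gives $\nu_m\le2C_2\varsigma$ for all $m\le M$. Thus $E_M\le C\ell$ and $\sigma_M\le C\varsigma$. One more application of Lemma \ref{step} gives the result.
\end{proof}

The rest of this section proves Lemma \ref{step}.

\subsubsection{Waves and function spaces}

We work on $I=[1,\tau]$ with $\tau\le64$. The norm $\|\cdot\|_\infty$ is taken on $I\times\R$, and the $C^l$ norms involve only derivatives in $x$. Fix an even real $\theta\in C_c^\infty(-1,1)$ with $\sum_{n\in\mathbb Z}\theta(\cdot-n)=1$, so that $\theta(0)=1$. Define
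\[
\Box_yw=e^{it\partial_x^2}\theta(\cdot-y)e^{-it\partial_x^2}w=G_y\,\theta(2it\partial_x)(w/G_y),\qquad
\|w\|_X=\sum_{n\in\mathbb Z}\|\Box_nw\|_\infty\ge\|w\|_\infty .
\]
By \eqref{qual}, $q\in X$. For the moment we assume
\begin{equation}\label{boot}
\|q\|_X\le A,
\end{equation}
and implicit constants depend only on $A,L,\Sigma$.

A function is \emph{band-limited} if its spectrum in $x$ lies in a fixed interval, independent of all parameters. A \emph{wave at $y$} is a function $G_ya$ whose amplitude $a$ is bounded and band-limited. All derivatives of $a$ in $x$ are then $O(\|a\|_\infty)$. For example, $\Box_yw$ is a wave at $y$. We have
\[
(i\partial_t+\partial_x^2)(G_ya)=G_y\Big(i\partial_t+i\frac{x-y}t\partial_x+\partial_x^2\Big)a,\qquad
\Box_{y'}(G_ya)=G_y\,\theta(2it\partial_x+y-y')a .
\]
By the first formula, the free solution equal to $G_y(1)a$ at $t=1$ is $G_ya^0$, where
\begin{equation}\label{free}
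a^0(t,x)=\big(e^{i(1-1/t)\partial^2}a\big)\big(y+(x-y)/t\big).
\end{equation}
By the second, $\Box_n(G_ya)=0$ for $|n-y|>Ck$ if $a$ has spectrum in $[-k,k]$ with $k\ge1$. Also, with absolute constants,
\begin{equation}\label{mult}
\|\Box_{y'}(G_ya)\|_\infty\lesssim\jb{y-y'}^{-2}\|a\|_{C^2},\qquad \|aw\|_X\lesssim\|a\|_{C^2}\|w\|_X .
\end{equation}

Let $P$ be a smooth, real, even Fourier multiplier, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\Pi=\partial_x^{-1}(1-P)$. Then $\Pi=\sum_{k=1,2,4,\dots}\Pi_k$, where $\Pi_k$ has kernel $\varpi(kx)$ and $\varpi$ is a Schwartz function with spectrum in $[-4,4]$. Differentiating the identity $\partial_x[\Pi,a]f=-[P,a]f-a_x\Pi f$ once more gives
\begin{equation}\label{comm}
\|[\Pi,a]f\|_{C^2}\lesssim\|a_x\|_{C^1}\|f\|_\infty .
\end{equation}
We will use two elementary bounds. If $g$ is a Schwartz function and $\Psi$ is a real quadratic polynomial with $|\Psi''|\lesssim1$, then
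\begin{equation}\label{osc}
\Big|\int g(x-x_0)fe^{i\Psi}dx\Big|\lesssim\frac{\|f\|_{C^l}}{\jb{\Psi'(x_0)}^{l}}\quad(l=1,2),\qquad
\int_1^{64}\frac{dt}{\jb{a+bt^{\pm1}}}\lesssim(1+|a|+|b|)^{-1/2}.
\end{equation}

\paragraph{The equation.}
Define $\kappa$ by $\frac12dK(\zeta e)=\kappa\zeta+\overline{\kappa\zeta}$, so that $r_x=\kappa q+\overline{\kappa q}$. Put $Q=|q|^2$, $r_0=Pr$, $B=rQ-V$ and
\[
U=2r_0PQ-PB,\qquad \cL=i\partial_t+\partial_x^2+U .
\]
Since $B_x=r_xQ$, we have $V=r_0Q-PB+(\Pi r_x)Q-\Pi(r_xQ)$. Thus $U$ is real and band-limited, and $\|U_x\|_\infty+\|V-U\|_\infty\lesssim1$. The function $U$ itself is bounded, but no implicit constant will depend on its size. Define
\begin{align*}
\cW_{123}&=w_1\bar w_2w_3-P(w_1\bar w_2)w_3-P(w_3\bar w_2)w_1,\\
\cT^+&=\Pi(\kappa w_4)\cW_{123}-\Pi(\kappa\cW_{123})w_4,\\
2\cT^-&=\Pi(\overline{\kappa w_4})\cW_{123}+\Pi(\overline{\kappa w_2})\cW_{143}
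-\Pi(\overline{\kappa\cW_{214}})w_3-\Pi(\overline{\kappa\cW_{234}})w_1 .
\end{align*}
We write $\cW(q)$ and $\cT^\pm(q)$ when all the arguments equal $q$. We have $Qq=2(PQ)q+\cW(q)$, and therefore
\begin{equation}\label{rxQ}
r_xQ=2r_xPQ+2\re\big(\kappa\cW(q)\big).
\end{equation}
Inserting these two identities in $Vq$, we turn \eqref{NLS} into
\begin{equation}\label{eq}
\cL q=-r_0\cW(q)-\cT^+(q)-\cT^-(q)+2q\,[\Pi,PQ]r_x .
\end{equation}

The quartic terms have a commutator structure. If $w_4=G_ya$ and $\cW_{123}=G_yb$, then
\begin{equation}\label{Tplus}
\cT^+=\cW_{123}[\Pi,a](\kappa G_y)-w_4[\Pi,b](\kappa G_y).
\end{equation}
With $Q_{ab}=w_a\bar w_b$, expanding the four cubic terms gives
\begin{align}
2\cT^-={}&-w_3[\Pi,(1-P)Q_{12}](\overline{\kappa w_4})-w_1[\Pi,(1-P)Q_{34}](\overline{\kappa w_2})\nonumber\\
&+w_1[\Pi,PQ_{32}](\overline{\kappa w_4})+w_3[\Pi,PQ_{14}](\overline{\kappa w_2}).\label{Tminus}
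\end{align}
The same formulas hold for the pieces $\cT_k^\pm$ in which $\Pi_k$ replaces $\Pi$.

\begin{Lemma}\label{coef}
We have $\|\kappa\|_{C^1}\lesssim1$. Both $r_t$ and $(\partial_t+iU)\kappa$ have the form $\partial_xO(1)+O(1)$. Moreover
\[
\int\sup_{t\in I}|\partial_xr_0|\,dx\lesssim1,\qquad \sup_{t\in I}\|u(t)-u(1)\|_{L^2}\lesssim\|q\|_X .
\]
\end{Lemma}

\begin{proof}
There are smooth functions $\kappa_1,\kappa_2$ of $(u,e)$ with $\kappa_x=\kappa_1q+\kappa_2\bar q$ and $(\partial_t+iV)\kappa=i\kappa_1q_x-i\kappa_2\bar q_x$. Also $r_t=2\re(i\kappa q_x)$. Every smooth function of $(u,e)$ is $O(1)$ in $C^1$, so the first assertions follow.

Let $\rho_n=\|\Box_nq\|_\infty$ and $m_l(x)=\sum_n\rho_n\jb{x-n}^{-l}$. Then $m_1^2\lesssim m_2$ and $\|m_1\|_{L^2}+\|m_2\|_{L^1}\lesssim\|q\|_X$. By \eqref{osc}, the convolution of $q$ with a Schwartz function is $O(m_2)$. If $w$ is a wave at $y$ and $\|f\|_{C^1}\lesssim1$, then
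\[
fw=\partial_x\Big(\frac{2t(x-y)}{i\jb{x-y}^2}fw\Big)+O\Big(\frac{\|w\|_\infty}{\jb{x-y}}\Big).
\]
Hence $\partial_xP(fq)$ and $\Pi(fq)$ are $O(m_1)$. In particular $b=\Pi q$ and $(1-P)\kappa=\Pi\kappa_x$ are $O(m_1)$. Using $q=Pq+b_x$ twice, and the symmetry of the Hessian, we get
\begin{align*}
r_x&=2\re\partial_x(\kappa b)-\tfrac12\nabla^2K(qe,be)+O(m_2)\\
&=\partial_x\big(2\re(bP\kappa)-\tfrac14\nabla^2K(be,be)+O(m_2)\big)+O(m_2).
\end{align*}
Only frequencies of $b$ in $[-4,4]$ contribute to $P(bP\kappa)$, and that part of $b$ is $O(m_2)$. So $|Pr_x|\lesssim m_2$, which gives the integral bound.

Let $f$ be a coordinate of $\R^N$. Then $(1-P)f(u)=\Pi(df(qe))=O(m_1)$. In \eqref{chain} the last term is $\re(f_1q^2)$ for a smooth function $f_1$ of $(u,e)$, because it changes sign when $q$ is replaced by $iq$. By \eqref{osc},
\[
|\partial_tPf(u)|\lesssim m_1+\sum_{n,n'}\rho_n\rho_{n'}\jb{2x-n-n'}^{-1}.
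\]
The right side has $L^2$ norm $O(\|q\|_X)$.
\end{proof}

\paragraph{The linear estimate.}
For $n\in\mathbb Z$ and $\xi\in\R$ consider the wave packet
\[
\phi_{n,\xi}=G_n\,\check\theta\Big(\frac{x-n}{2t}-\xi\Big)\exp\Big(i\int_1^tU(s,n+2s\xi)\,ds\Big).
\]
Then $|\Box_nw(t,n+2t\xi)|=|\jb{w,\phi_{n,\xi}}|/(2\sqrt t)$. To compute $\cL\phi_{n,\xi}$ one replaces $\check\theta$ by $\check\theta''/4t^2+(U(t,x)-U(t,n+2t\xi))\check\theta$. So $\phi_{n,\xi}$ and $\cL\phi_{n,\xi}$ are waves at $n$ that decay rapidly away from the ray $x=n+2t\xi$, uniformly in $n$ and $\xi$. Define
\[
\|F\|_Z=\sum_n\sup_{\xi\in\R,\,t\in I}\Big|\int_1^t\jb{F,\phi_{n,\xi}}\,ds\Big|\lesssim\|F\|_X,\qquad
\|w\|_{X^1}=\|w\|_X+\|\cL w\|_X,
\]
\[
[w]=\|w\|_X^{1/2}\|w\|_{X^1}^{1/2},\qquad
\|z\|_Y=\inf\Big\{\sum_i[z_i]:\ z=\sum_iz_i\Big\}\ge\|z\|_X .
\]
The operator $\Box_n$ commutes with $i\partial_t+\partial_x^2$. The commutator $[U,\Box_n]w$ is bounded by $C\sum_{|n'-n|\le C}\|\Box_{n'}w\|_\infty$. By the Cauchy--Schwarz inequality, $\sum_n[\Box_nw]\lesssim[w]$. So every $z\in Y$ is a sum of waves $z_i$ with $\sum[z_i]\lesssim\|z\|_Y$.

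\begin{Lemma}\label{duh}
For $F\in X$ there is a unique $z=\cL^{-1}F\in X$ with $\cL z=F$ and $z(1)=0$. It satisfies
\[
\|z\|_X\lesssim\|F\|_Z,\qquad \|z\|_Y\lesssim\|F\|_Z^{1/2}\|F\|_X^{1/2}\lesssim\|F\|_X .
\]
\end{Lemma}

\begin{proof}
The free Duhamel operator and multiplication by $U$ are bounded on $X$, by \eqref{free} and \eqref{mult}. A Volterra series gives existence. Next,
\begin{equation}\label{test}
i\frac d{dt}\jb{z,\phi_{n,\xi}}=\jb{\cL z,\phi_{n,\xi}}-\jb{z,\cL\phi_{n,\xi}},
\end{equation}
and the last term is bounded by $C\sum_{|n'-n|\le C}\|\Box_{n'}z(t)\|_{L^\infty}$. Integrate, take the supremum in $\xi$ and time, sum in $n$ and apply Gronwall's inequality. This gives the first bound and uniqueness. The second bound follows from the first.
\end{proof}

We also write $\cL^{-1}F$ when $F$ is merely bounded and a solution in $X$ exists. It is unique by the lemma, so uniformly convergent sums of sources may be solved term by term.

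\subsubsection{Interaction of separated waves}

Let $w_i$ be waves at $y_i$. Then $\cW_{123}$ is a wave at $y_1-y_2+y_3$, of size $O(\prod\|w_i\|_X)$. To this triple we attach
\[
D=1+\max(|y_1-y_2|,|y_3-y_2|),\qquad d=1+\min(|y_1-y_2|,|y_3-y_2|).
\]

\begin{Lemma}\label{nf}
If $\|w_i\|_{X^1}\le1$, then $\cW_{123}=\cL\alpha+\beta$, where $\alpha$ is a wave at $y_1-y_2+y_3$, $\|\alpha\|_\infty\lesssim(Dd)^{-1}$ and $\|\beta\|_\infty\lesssim D^{-1}$.
\end{Lemma}

\begin{proof}
If $D\lesssim1$ take $\alpha=0$. Otherwise assume by symmetry that $D=1+|y_1-y_2|$. Then $P(w_1\bar w_2)=0$, so $\cW_{123}=w_1H_x$ with $H=\Pi(w_3\bar w_2)$, and $\|H\|_\infty\lesssim1/d$. Since $U$ is real,
\[
iH_t+H_{xx}=2(1-P)(w_3\partial_x\bar w_2)+\Pi\big(\bar w_2\cL w_3-w_3\overline{\cL w_2}\big).
\]
We have $\partial_xw_l=i\frac{x-y_l}{2t}w_l+O(1)$ for $l=1,2$, and $[P,x]$ is bounded. Therefore
\begin{equation}\label{nfid}
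\cL(w_1H)=H\cL w_1+w_1(iH_t+H_{xx})+2H_x\partial_xw_1=\frac{i(y_2-y_1)}t\,w_1H_x+O(1).
\end{equation}
Take $\alpha=t\,w_1H/(i(y_2-y_1))$.
\end{proof}

The following quantity will control the gradient of the phases:
\[
\cJ_y(w)=\sup_{\xi\in\R,\,t\in I}\Big|\int_1^ts\,P(\kappa w)(s,y+2s\xi)\,ds\Big| .
\]

\begin{Lemma}\label{far}
Let $\Lambda$ be one plus the diameter of the set of points $y_i$ involved in each estimate, including $y$ in the second. Then
\[
\|\cL^{-1}(r_0\cW_{123})\|_Y\lesssim\Lambda^{-\delta}\prod_{i\le3}[w_i],\quad
\cJ_y(\cW_{123})\lesssim\Lambda^{-\delta}\prod_{i\le3}[w_i],\quad
\|\cL^{-1}\cT^\pm\|_Y\lesssim\Lambda^{-\delta}\prod_{i\le4}[w_i].
\]
\end{Lemma}

\begin{proof}
The quantities $\|r_0\cW_{123}\|_X$, $\cJ_y(\cW_{123})$ and $\|\cT_k^\pm\|_X$ are $O(\prod\|w_i\|_X)$. For the last one, note that $\Pi_k$ gains a factor $1/k$ and that only $O(k)$ of the blocks $\Box_n\cT_k^\pm$ are nonzero. Below we normalize $\|w_i\|_{X^1}=1$ and prove gains for the $Z$ norms and for $\cJ_y$. Taking geometric means, as in Lemma \ref{duh}, we keep the square root of each gain, multiplied by $\prod[w_i]$.

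\paragraph*{The cubic term.}
Only $O(1)$ values of $n$ contribute to $\|r_0\cW_{123}\|_Z$. Use Lemma \ref{nf} and move $\cL$ from $\alpha$ to $r_0\phi$, where $\phi=\phi_{n,\xi}$. We have
\[
\cL(r_0\phi)=r_0\cL\phi+\phi\,(i\partial_t+\partial_x^2)r_0+2\phi_x\partial_xr_0 .
\]
The first two terms are $O(1)$ in $L^1(I\times\R)$ by Lemma \ref{coef}. So is the third, by the same lemma and $\int_I|\phi_x|\,dt\lesssim\int_I\jb\xi\jb{x-n-2t\xi}^{-2}dt\lesssim1$. Hence $\|r_0\cW_{123}\|_Z\lesssim D^{-1}\lesssim\Lambda^{-1}$.

\paragraph*{The phase term.}
Let $w$ be a wave at $y'$ and $M=1+|\xi|+|y-y'|$. By \eqref{osc} the integral in $\cJ_y(w)$ is $O(M^{-1/2}\|w\|_\infty)$. In particular
\begin{equation}\label{Jwave}
\cJ_y(w)\lesssim\jb{y-y'}^{-1/2}\|w\|_\infty .
\end{equation}
For $w=\cW_{123}$ we also use $\kappa\cL\alpha=i\partial_t(\kappa\alpha)+\kappa\alpha_{xx}-i\alpha(\partial_t+iU)\kappa$. We integrate by parts against the kernel of $P$, centred on the ray, using Lemma \ref{coef}. Each derivative costs at most $M$, so the integral is $O(M^2/D)$. Now
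\begin{equation}\label{min}
\min(M^{-1/2},aM^2)\le a^{1/5}\qquad(a>0).
\end{equation}
Thus $\cJ_y(\cW_{123})\lesssim\min(\jb{y-y'}^{-1/2},D^{-1/5})\lesssim\Lambda^{-1/5}$.

\paragraph*{The quartic terms.}
Each term of $\cT_k^\pm$ has the form
\[
F^+=\Pi_k(\kappa w)\,v\qquad\text{or}\qquad F^-=\Pi_k(\overline{\kappa w})\,v ,
\]
where $w$ and $v$ are waves at points $y$ and $y'$. One of them is a cubic term, with parameters $D,d$, and the other is the remaining $w_i$. Note that $\Lambda\lesssim D+|y-y'|$. We claim that
\begin{equation}\label{claim}
\|F^+\|_Z\lesssim\min\Big\{(k+|y-y'|)^{-\frac12},\Big(\frac{k^2}D\Big)^{\frac15}\Big\},\qquad
\|F^-\|_Z\lesssim\min\Big\{\jb{y-y'}^{-\frac12},\Big(\frac{1+k/d}D\Big)^{\frac15}\Big\}.
\end{equation}
Only $|n-y'|\lesssim k$ contribute. Writing $f^h=f(\cdot-h)$, we have $\int\jb{F^\pm,\phi}\,dt=\int\varpi(kh)\,\mathcal I^\pm\,dh$, where
\[
\mathcal I^+=\iint\kappa^hw^hv\,\bar\phi\,dx\,dt,\qquad \mathcal I^-=\iint\overline{\kappa^hw^h}\,v\,\bar\phi\,dx\,dt .
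\]
On the ray $x=n+2t\xi$, the phases of the two integrands have $x$-derivatives $\xi+(2n-y-y'-h)/2t$ and $-\xi+(y+h-y')/2t$. So \eqref{osc} gives
\begin{equation}\label{I1}
|\mathcal I^\pm|\lesssim\jb hM_\pm^{-1/2},\qquad M_+=1+|\xi|+|2n-y-y'|,\quad M_-=1+|\xi|+|y-y'| .
\end{equation}
The integral in $h$ yields a factor $1/k$. The sum in $n$ then gives the first entry of each minimum in \eqref{claim}.

For the second entries, write the cubic term as $\cL\alpha+\beta$. The contribution of $\beta$ to $\mathcal I^\pm$ is $O(1/D)$. Let $(f,g)$ be the pair $(w^h,v)$ with the cubic term replaced by $\alpha$. We have
\begin{align*}
g\cL f+f\cL g&=(i\partial_t+2U)(fg)+f_{xx}g+fg_{xx},\\
\bar f\cL g-g\overline{\cL f}&=i\partial_t(\bar fg)+\bar fg_{xx}-\bar f_{xx}g .
\end{align*}
Multiply these by $\kappa^h\bar\phi$ and $\overline{\kappa^h}\bar\phi$ respectively, and integrate. Translation commutes with $\cL$ up to $|U-U^h|\lesssim|h|$. So on each left side one term is the one we want, and the rest is $O(\jb h\|\alpha\|_\infty)$.

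On the right we integrate by parts in time. The potential is absorbed in the combinations
\[
(\partial_t+iU)\kappa^h=\partial_xO(1)+O(\jb h),\qquad (\partial_t+iU)\bar\phi=O(\jb\xi^2),
\]
the first of them conjugated in the case of $\mathcal I^-$. We then integrate the $\partial_x$ by parts. Here and below, powers of $\jb{x-n-2t\xi}$ are absorbed by the decay of $\phi$. Near the ray an $x$-derivative of $f$, $g$ or $\phi$ costs at most $\jb h(k+M_\pm)$. In the second identity the leading second derivatives combine:
\[
\bar fg_{xx}-\bar f_{xx}g=\frac{(x-y-h)^2-(x-y')^2}{4t^2}\bar fg+O\big(\jb h(k+M_-)\|\alpha\|_\infty\big)=O\big(\jb h^2kM_-^2\|\alpha\|_\infty\big).
\]
Since $\|\alpha\|_\infty\lesssim(Dd)^{-1}$, we obtain
\[
|\mathcal I^+|\lesssim\jb h^2\,\frac{k^2}D\,M_+^2,\qquad |\mathcal I^-|\lesssim\jb h^2\,\frac{1+k/d}D\,M_-^2 .
\]
Together with \eqref{I1} and \eqref{min}, this proves \eqref{claim}.

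It remains to sum in $k$. Comparing $k+|y-y'|$ with $D^{1/4}$, we get $\|\cT_k^+\|_Z\lesssim(k+\Lambda)^{-1/10}$. The square roots have sum $O(\Lambda^{-\delta})$.

In all four terms of $\cT_k^-$ we have $|y-y'|=S:=|y_1-y_2+y_3-y_4|$. Put
\[
\lambda=1+\min\big(|y_1-y_2|+|y_3-y_4|,\ |y_3-y_2|+|y_1-y_4|\big).
\]
Then $\lambda\le2d+S$ for each of the four triples. Let first $k\le\lambda\Lambda^{1/4}$. If $S\le\Lambda^{1/4}$, then $D\gtrsim\Lambda$ and $k/d\lesssim\Lambda^{1/2}$. So, whatever the size of $S$, \eqref{claim} gives $\|\cT_k^-\|_Z\lesssim\Lambda^{-1/10}$. There are $O(1+\log\Lambda)$ such $k$, and their total contribution is $O(\Lambda^{-\delta})$.

Let now $k>\lambda\Lambda^{1/4}$. As $\cT^-_k$ is symmetric in $w_1,w_3$, we may assume that the first entry in $\lambda$ is the smaller one. Formula \eqref{Tminus} gives $\|\cT_k^-\|_\infty\lesssim\lambda k^{-2}\prod\|w_i\|_X$, and hence $\|\cT_k^-\|_X\lesssim\lambda k^{-1}\prod\|w_i\|_X$. These terms have sum $O(\Lambda^{-1/4}\prod[w_i])$.
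\end{proof}

\subsubsection{Proof of Lemma \ref{step}}

\paragraph*{The approximate solution.}
Let $a_j^0$ be given by \eqref{free}. Expanding the exponential and using Bernstein's inequality, we get
\begin{equation}\label{a0}
|a_j^0|\le\eps_j+2\omega_j,\qquad |\partial_xa_j^0|\le3\omega_j/t ,
\end{equation}
and the spectrum of $a_j^0$ lies in $[-1/t,1/t]$. Define
\[
Q_j=|\Box_{y_j}q|^2,\qquad V_j=U-r_0Q_j,\qquad
\varphi_j(t,x)=\int_1^tV_j\Big(s,y_j+\frac st(x-y_j)\Big)ds,
\]
\[
w_j=G_{y_j}e^{i\varphi_j}a_j^0,\qquad z=q-\sum_jw_j,\qquad \eta_j=\|\partial_x\varphi_j\|_\infty,\qquad
\cZ=\|z\|_Y+\sum_j\eps_j\eta_j .
\]
The phase $\varphi_j$ is real and band-limited, and $\eta_j\lesssim1$. So each derivative of $e^{i\varphi_j}$ in $x$ of positive order is $O(\eta_j)$. We compute
\[
\cL w_j=r_0Q_jw_j+R_j,\qquad R_j=G_{y_j}\big(2\partial_xe^{i\varphi_j}\,\partial_xa_j^0+a_j^0\,\partial_x^2e^{i\varphi_j}\big),\qquad \|R_j\|_X\lesssim\eps_j\eta_j .
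\]
Thus $z(1)=0$, and by \eqref{eq}
\begin{equation}\label{zeq}
\cL z=-r_0\Big(\cW(q)+\sum_jQ_jw_j\Big)-\cT^+(q)-\cT^-(q)+2q[\Pi,PQ]r_x-\sum_jR_j .
\end{equation}
We will show that \eqref{boot} and $\cZ\le1$ imply
\begin{equation}\label{goal}
\cZ\lesssim\cR:=\Theta+\sigma(\Omega+\cZ)+\cZ^2 .
\end{equation}

Write $z$ as a sum of waves $w_i$ at points $y_i$, with $\eps_i:=[w_i]$ and $\sum\eps_i\lesssim\cZ$. Add these to the list of the $w_j$ and call their indices \emph{new}. Put $\nu_i=1$ for new indices and $\nu_j=\omega_j/\eps_j+\eta_j$ for the old ones. Now $q$ is the sum of the whole list. Each member $w_i=G_{y_i}b_i$ satisfies
\begin{equation}\label{list}
\|b_i\|_\infty\lesssim\eps_i,\qquad \|\partial_xb_i\|_{C^3}\lesssim\eps_i\nu_i\lesssim\eps_i,\qquad [\Box_nw_i]\lesssim\eps_i\jb{n-y_i}^{-2}.
\end{equation}
By the last bound we can sum Lemma \ref{far} and \eqref{Jwave} over blocks. So they hold for members of the list, with $\eps_i$ in place of the norms.

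Consider a family of numbers indexed by pairs, triples or quadruples from the list. Let $\Delta$ be the diameter of the corresponding points. We call the family \emph{admissible} if it is bounded by
\[
C\Delta^{-\delta}\prod\eps_i\quad\text{for }\Delta\ge1,\qquad\qquad C\Big(\Delta+\sum\nu_i\Big)\prod\eps_i\quad\text{for }\Delta\le1 .
\]
The diameter is attained by a pair. So the sum of an admissible family is bounded by a constant times
\[
\sum_{i,l}\eps_i\eps_l\,\vartheta(|y_i-y_l|)+\sum_{|y_i-y_l|\le1}\eps_i\nu_i\eps_l .
\]
Pairs of old indices contribute $O(\Theta+\sigma(\Omega+\cZ))$, mixed pairs $O(\sigma\cZ)$, and pairs of new indices $O(\cZ^2)$. Hence every admissible family has sum $O(\cR)$.

When $\Delta\le1$ we write all the functions involved as $G_y\tilde b_i$, where $y$ is one of the points. Then
\begin{equation}\label{close}
\|\partial_x\tilde b_i\|_{C^3}\lesssim\eps_i(\Delta+\nu_i).
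\end{equation}

\paragraph*{Quadratic terms.}
The families $\|\partial_xP(w_a\bar w_b)\|_\infty$ and $\sup_y\|\partial_x(\Box_yw_a\overline{\Box_yw_b})\|_\infty$ are admissible. For $\Delta\ge1$ this follows from \eqref{osc} and \eqref{mult}. For $\Delta\le1$ it follows from \eqref{close}, because every $\Box_y$ acts on amplitudes as a bounded convolution. Therefore
\begin{equation}\label{quad}
\|\partial_xPQ\|_\infty+\sup_j\|\partial_xQ_j\|_\infty\lesssim\cR .
\end{equation}
By \eqref{mult} and \eqref{comm}, $\|q[\Pi,PQ]r_x\|_X\lesssim\cR$.

\paragraph*{Quartic terms.}
The families $\|\cL^{-1}\cT^\pm\|_Y$ are admissible. For $\Delta\ge1$ this is Lemma \ref{far}. For $\Delta\le1$ we apply \eqref{comm} and \eqref{close} to \eqref{Tplus} and \eqref{Tminus}, which bounds $\|\cT^\pm\|_X$ as required.

\paragraph*{Cubic terms.}
Put
\[
\cW^y_{abc}=\cW_{abc}+\Box_yw_a\,\overline{\Box_yw_b}\,w_c .
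\]
The last term has $X$ norm $O(\eps_a\eps_b\eps_c\jb{y-y_a}^{-2}\jb{y-y_b}^{-2})$. Replacing $P$ and $\Box_y$ by the identity makes $\cW^y_{abc}$ vanish. On amplitudes both operators are convolutions with kernels of integral one. So if $y,y_a,y_b,y_c$ have diameter $\Delta\le1$, then \eqref{close} gives
\begin{equation}\label{cubclose}
\|\cW^y_{abc}\|_X\lesssim\eps_a\eps_b\eps_c(\Delta+\nu_a+\nu_b+\nu_c).
\end{equation}
With Lemma \ref{far}, this shows that $\|\cL^{-1}(r_0\cW^{y_c}_{abc})\|_Y$ is admissible. The sum of the $\cW^{y_c}_{abc}$ differs from $\cW(q)+\sum_jQ_jw_j$ by the terms $\Box_{y_c}w_a\overline{\Box_{y_c}w_b}\,w_c$ with $c$ new. Their $X$ norms are admissible because $\nu_c=1$. We have now estimated every term of \eqref{zeq}, and
\begin{equation}\label{zY}
\|z\|_Y\lesssim\cR+\sum_j\eps_j\eta_j .
\end{equation}

\paragraph*{The phases.}
By \eqref{rxQ},
\[
\partial_xV_j=r_0\partial_x(2PQ-Q_j)-[P,2PQ-Q_j]r_x-2\re P\big(\kappa(\cW(q)+Q_jq)\big).
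\]
The first two terms are $O(\cR)$ by \eqref{quad}. Also $\cW(q)+Q_jq=\sum_{a,b,c}\cW^{y_j}_{abc}$. Differentiating the definition of $\varphi_j$, we get
\[
\eta_j\lesssim\cR+\sum_{a,b,c}\cJ_{y_j}(\cW^{y_j}_{abc}).
\]
The family $\eps_j\cJ_{y_j}(\cW^{y_j}_{abc})$, indexed by $(j,a,b,c)$, is admissible. For $\Delta\le1$ this is \eqref{cubclose}. For $\Delta\ge1$ use Lemma \ref{far} for $\cW_{abc}$, and \eqref{mult} and \eqref{Jwave} for the other term. So $\sum\eps_j\eta_j\lesssim\cR$. With \eqref{zY} this proves \eqref{goal}.

\paragraph*{Closing the bootstrap.}
By \eqref{mult} and \eqref{a0}, $\|q\|_X\le C_*E+C\cZ$, where $C_*$ is absolute. We fix $A=C_*L+2$. By \eqref{goal} there is $\zeta>0$ such that, for small $\sigma$, the bounds $\|q\|_X\le A$ and $\cZ\le\zeta$ on $[1,\tau]$ imply
\begin{equation}\label{final}
\cZ\le C(\Theta+\sigma\Omega)\le C'\sigma E\le\zeta/4,\qquad \|q\|_X\le A-1 .
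\end{equation}
These hold for $\tau=1$. We pass from $\tau$ to $\tau+h$, where $h$ may depend on the solution but not on $\tau$.

On $[1,64]$ the functions $q$ and $z$ belong to $X^1$, and the $\partial_xV_j$ are uniformly bounded. By \eqref{test} and the definition of $\varphi_j$, the quantities $\|q\|_X$ and $\sum\eps_j\eta_j$ increase by $O(h)$. Given a decomposition $z=\sum z_i$ on $[1,\tau]$, continue each $z_i$ by solving $\cL z_i=0$. By \eqref{test}, this at most doubles $[z_i]$ if $h$ is small. The rest of $z$ is $\cL^{-1}(\mathbf 1_{t>\tau}\cL z)$, whose $Y$ norm is $O(h^{1/2})$ by Lemma \ref{duh}. So for small $h$ the bounds $\|q\|_X\le A$ and $\cZ\le\zeta$ hold on $[1,\tau+h]$. After finitely many steps \eqref{final} holds on $[1,64]$. In particular $\|q\|_X\lesssim E$, and Lemma \ref{coef} gives the bound for $u(t)-u(1)$.

\paragraph*{The new configuration.}
At $t=64$ let $m_j$ be the convolution of $e^{i\varphi_j}$ with a fixed nonnegative Schwartz function of integral one and spectrum in $[-1/16,1/16]$. Then $|m_j|\le1$, $|m_j'|\le\eta_j$ and $\|e^{i\varphi_j}-m_j\|_{C^2}\lesssim\eta_j$. Hence
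\[
q(64)=\sum_jG_{y_j}m_ja_j^0+\sum_n\Box_n\tilde z,\qquad \sum_n\|\Box_n\tilde z\|_{L^\infty}\lesssim\cZ .
\]
The rescaled function is $8q(64t,8x)$, and $8G_y(64,8x)=G_{y/8}(1,x)$. All rescaled amplitudes have spectrum in $[-1,1]$. By \eqref{a0}, the $j$-th one is bounded by $\eps_j':=\eps_j+2\omega_j$, and its derivative by $\frac38\omega_j+24\eps_j\eta_j$. The terms $\Box_n\tilde z$ give new points of total weight $O(\cZ)$. Thus $E'\le E+2\Omega+C\cZ$ and $\Omega'\le\frac38\Omega+C\cZ$. With \eqref{final} this gives \eqref{rec} for small $\sigma_*$.

\paragraph*{Perturbations.}
Let $\|\psi(1)\|_{L^2}\le1$. By \eqref{lin}, $\big|\frac d{dt}\|\psi\|_{L^2}^2\big|\lesssim\|q\psi\|_{L^2}^2$. So $\psi$ and $\cL\psi$ are $O(1)$ in $L^\infty L^2$, and it suffices to show that
\[
\int_I\|q\psi\|_{L^2}^2\,dt=\int_I\jb{P(\psi\bar q),\psi\bar q}\,dt+\int_I\jb{q\,(1-P)(\psi\bar q),\psi}\,dt\lesssim\sigma .
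\]
The frequencies of $\psi\,\overline{\Box_nq}$ in $[-2,2]$ come only from the $\Box_{n'}\psi$ with $|n'-n|\le C$. The blocks of $\psi$ are almost orthogonal in $L^2$, so the first integral is $O(\sum_n\rho_n^2)$. This is $O(\sigma)$, because $\rho_n\lesssim\sigma+\cZ\lesssim\sigma$ by \eqref{list} and \eqref{final}.

For the second integral, observe that \eqref{nfid} did not use that $w_3$ is a wave. It holds for $w_3=\psi$, with $H$ and the error bounded in $L^\infty L^2$. Pair it with $t\psi$ and move $\cL$ to the right. After a geometric mean with the trivial bound we get, for waves $w_1,w_2$,
\[
\Big|\int_I\jb{w_1(1-P)(\psi\bar w_2),\psi}\,dt\Big|\lesssim\jb{y_1-y_2}^{-1/2}[w_1][w_2].
\]
By \eqref{list}, the second integral is at most $C\sum_{a,b}\eps_a\eps_b\jb{y_a-y_b}^{-\delta}\lesssim\sigma+\cZ\lesssim\sigma$. This completes the proof of Lemma \ref{step}, and so of Lemma \ref{apriori} and Theorem \ref{main}. \qed

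\section{Proof of Proposition \ref{self}}\label{sec:self}

A datum with a single jump at the origin is invariant under scaling, and so is \eqref{bounds}. By uniqueness the solution has the form $g(x/\sqrt t)$. In a chart, \eqref{chart} becomes $g''+\Gamma(g)(g')^2=\frac i2xg'$. Since $g$ is Lipschitz it is smooth, and this is the stated equation.

Let now $\Var u_0\le c$. The maps $u(\lambda^2t,x_0+\lambda x)$ satisfy \eqref{bounds} uniformly in $\lambda$. By \eqref{chain} their time derivatives have the form $\partial_xO(1)+O(1)$ locally in $t>0$. Being uniformly Lipschitz in $x$, they are therefore uniformly $\frac12$-H\"older in $t$. So every sequence of them has a subsequence that converges locally uniformly. By \eqref{null} the limit is a weak solution.

The data $u_0(x_0+\lambda x)$ converge for $x\ne0$ to the step function in the statement. By Fatou's lemma the limit satisfies \eqref{bounds} with this datum and with $Cc$ on the right side. This is all that the uniqueness argument in the proof of Theorem \ref{main} requires. Hence the limit is the self-similar solution, and the whole family converges. \qed

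\end{document}
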